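\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title[Thin-film droplets with nonzero contact angle]{Thin-film droplets with nonzero contact angle in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K65, 35K25, 35R35, 35B35, 76A20}
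\keywords{Thin-film equation; partial wetting; pinned contact line; degenerate parabolic equations; weighted estimates; stability}

\begin{abstract}
We consider the equation $h_t+\dv(h^n\nabla\Delta h)=0$ for compactly supported droplets in $\bR^d$ that meet the substrate at a nonzero angle. Either the angle is prescribed and $0<n<3$, or the contact line is pinned and $0<n<4$. The second case includes the no-slip exponent $n=3$. In both cases, and for every $d\ge1$, we prove local well-posedness for droplets of arbitrary shape and exponential stability of the equilibrium droplets. The moving contact line is real analytic at positive times. The proofs rest on a weighted maximal regularity theorem for a degenerate fourth-order operator.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Settings}
Let $d\ge1$ and $n>0$. In the lubrication approximation, the height $h\ge0$ of a viscous droplet and its wetted set $\Omega(t)=\{h(t,\cdot)>0\}\subset\bR^d$ satisfy
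\begin{equation}\label{tfe}
\begin{cases}
h_t+\dv(h^n\nabla\Delta h)=0&\text{in }\Omega(t),\\
h=0,\quad h^n\nabla\Delta h=0&\text{on }\partial\Omega(t).
\end{cases}
\end{equation}
The physical dimension is $d=2$. The exponents $n=1,2,3$ correspond to Darcy flow, Navier slip, and no slip. One more condition is needed at the contact line $\partial\Omega(t)$. We treat a \emph{moving} contact line with prescribed angle (partial wetting) and a \emph{pinned} contact line:
\begin{align}
&|\nabla h|=1\quad\text{on }\partial\Omega(t),&&0<n<3;\tag{M}\\
&\Omega(t)=\Omega(0),&&0<n<4.\tag{P}
\end{align}
The equilibria we consider are the caps $(R^2-|x-x_0|^2)_+/(2R)$ in case (M). In case (P) they are the positive multiples of the torsion function of a connected wetted set.

For smooth data our results read as follows. Regular solutions are introduced in Definition \ref{def:reg}.

\begin{theorem}\label{thm:demo}
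Let $\Omega\subset\bR^d$ be a bounded open set with smooth boundary. Let $h_0\in C^\infty(\overline\Omega)$ be positive in $\Omega$, with $h_0=0$ and $\nabla h_0\ne0$ on $\partial\Omega$. In case \textup{(M)} assume $|\nabla h_0|=1$ on $\partial\Omega$. Then, for some $T>0$, problem \eqref{tfe} with \textup{(M)} or \textup{(P)} has a unique regular solution on $[0,T]$ with $h(0)=h_0$. In case \textup{(M)} the contact line is real analytic in space and time for $t>0$. If $h_0$ is close to an equilibrium, then the solution is global and converges exponentially to an equilibrium.
\end{theorem}

The precise statements, which allow less regular data, are Theorems \ref{thm:local} and \ref{thm:stab}.

\subsection{Relevant literature}
Most results on (M) are one-dimensional. Weak solutions were constructed in \cite{Otto,BGK,Mellet}, and their uniqueness was recently studied in \cite{TC}. Well-posedness was proved by Kn\"upfer for $n=2$ \cite{K1} and for $0<n<14/5$ outside a finite set of resonant exponents \cite{K2}, and by Kn\"upfer and Masmoudi for $n=1$ \cite{KM}. For $n=1$, relaxation to equilibrium was established in \cite{Ess,MMT}. Shear-thinning films are treated in \cite{GLN}.

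For $d\ge2$, the closest earlier work is that of Degtyarev \cite{Deg}, who proved local classical solvability in partial wetting for $n=2$. To our knowledge, well-posedness of (M) was open for all other exponents when $d\ge2$, and for $14/5\le n<3$ when $d=1$. We know of no earlier nonlinear stability theorem for the caps when $d\ge2$.

The pinned problem was analyzed in one dimension by Eggers and Fontelos \cite{EF}, using asymptotic and numerical methods. We are not aware of a well-posedness theorem for it when $d\geq2$.

Zero contact angle is a different regime, which we do not treat; see \cite{GKO,John,Seis,GP,GW}.

\subsection{Main ideas and approaches}
Near the contact line, both problems linearize to
\[
u_t+\dv(x_d^n\nabla\Delta u)=f,
\]
with a Neumann condition for (M) and a Dirichlet condition for (P). We carry over to this equation the method that Dong, Phan, and Tran \cite{DPT2} developed for $u_t-x_d^\alpha a_{ij}D_{ij}u=f$; see also \cite{DPT1}. Three of its ingredients are used.
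\begin{enumerate}
\item A low-order estimate is obtained from the divergence form of the equation. It is then lifted to top order by rescaling to uniformly parabolic problems, an idea that goes back to Krylov \cite{Kr}.
\item Homogeneous solutions are estimated on cylinders adapted to the degeneracy, by tangential differentiation and an ordinary differential equation in $x_d$.
\item Interpolation allows an arbitrarily high power of $x_d$ as the weight on the right-hand side of the local estimates.
\end{enumerate}
In our setting the energy controls only a fraction of a tangential derivative when $n>2$. We overcome this by combining the first and third ingredients in Lemma \ref{lem:hom}. We also measure solutions just below the first singular power of $x_d$. No expansion at the contact line is then needed, and no exponent $n$ is resonant.

The nonlinear part uses known devices: a graph parametrization as in \cite{DH}, the parameter trick of Angenent \cite{Ang} and Koch \cite{Koch}, and a discrete-time form of the principle of normal stability \cite{PSZ}.

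\subsection*{Organization of the paper}
Section \ref{sec:main} fixes the notation and states the results. Section \ref{sec:pre} collects auxiliary estimates. The linear theory is developed for the model equation in Section \ref{sec:flat} and for bounded domains in Section \ref{sec:dom}. Theorem \ref{thm:local} is proved in Section \ref{sec:loc}, and Theorem \ref{thm:stab} in Section \ref{sec:stab}.

\section{Function spaces, regular solutions, and main results}\label{sec:main}

\subsection{Cylinders and function spaces}
Put $\ell=0$ in case (M) and $\ell=1$ in case (P). Set
\[
\beta=4-n,\qquad \sigma_*=\max\Big\{1,\,3-n,\,\frac{5-n}2\Big\},\qquad\sigma^*=\min\{3,\beta+\ell\}.
\]
Then $\sigma_*<\sigma^*$ for $0<n<3+\ell$. We call $\sigma\in(\sigma_*,\sigma^*)\setminus\{2\}$ \emph{admissible}, and we fix one such $\sigma$. We also fix $p=4(d+4)$ and $\gamma=1/2$. The letter $N$ denotes constants that may change from line to line.

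Let $\Omega$ be a bounded open set with smooth boundary and outer normal $\nu$. Write $\delta(x)=\operatorname{dist}(x,\partial\Omega)$. For $z=(t,x)$ with $x\in\Omega$, and $r=\delta(x)$, put
\[
Q(z)=(t-r^\beta,t)\times B_{r/4}(x).
\]
For $Q=Q(z)$ let $\|f\|_{p,Q}=(\fint_Q|f|^p)^{1/p}$. Let $\|f\|_{\gamma,Q}$ be the $C^{\gamma/4,\gamma}$ norm of $f$ after $Q$ has been rescaled to $(-1,0)\times B_1$. Define
\[
[w]_Q=r^{-\sigma}\big(r^\beta\|w_t\|_{p,Q}+r^3\|D^3w\|_{p,Q}+r^4\|D^4w\|_{p,Q}\big).
\]
For $0<T\le1$, the spaces $F_T$ and $E_T=E_T^\sigma$ consist of the functions on $(-\infty,T)\times\Omega$ that vanish for $t\le0$ and have finite norm
\[
\|f\|_{F_T}=\sup_{z:\,t\le T}\delta(x)^{\beta-\sigma}\|f\|_{p,Q(z)},\qquad
\|w\|_{E_T}=\sup_{z:\,t\le T}[w]_{Q(z)}.
\]
For functions $w\in C^4(\Omega)$ of $x$ alone, let
\[
|w|_\sigma=\sum_{k=0}^4\sup\delta^{(k-\sigma)_+}|D^kw|,\qquad
\|w\|_{X^\sigma}=|w|_\sigma+\sup_z\delta(x)^{4-\sigma}\|D^4w\|_{\gamma,Q(z)}.
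\]
As $\sigma>1$, the space $X^\sigma$ embeds compactly into $C^1(\overline\Omega)$. The subspaces $E_T^0\subset E_T$ and $X_0\subset X^\sigma$ are defined by the condition
\begin{equation}\label{bc}
\partial_\nu w=0\ \text{ on }\partial\Omega\ \text{ in case (M)},\qquad w=0\ \text{ on }\partial\Omega\ \text{ in case (P)}.
\end{equation}

\subsection{Regular solutions}
\begin{definition}\label{def:reg}
A \emph{regular solution} on $[0,T]$ is a function $h=\hat h_+$ with the following properties.
\begin{enumerate}
\item The functions $\hat h$ and $\nabla\hat h$ are continuous on $[0,T]\times\bR^d$, the set $\{\hat h\ge0\}$ is compact, and $\nabla\hat h\ne0$ on $\{\hat h=0\}$.
\item In $\{h>0\}$, the derivatives $h_t$ and $D^kh$, $k\le4$, are continuous, the equation in \eqref{tfe} holds, and $|D^kh|\le Nh^{-(k-\sigma)_+}$.
\item Condition (M), respectively (P), holds.
\end{enumerate}
\end{definition}
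Since $\sigma>3-n$, the flux $h^n\nabla\Delta h$ of a regular solution tends to zero at the contact line. Since $\sigma>(5-n)/2$, the dissipation $\int h^n|\nabla\Delta h|^2$ is finite.

A \emph{reference droplet} is a function $H\in X^{\sigma'}$, for some admissible $\sigma'>\sigma$, that is positive in $\Omega$ and satisfies $H=0$, $\nabla H\neq0$ on $\partial\Omega$. In case (M) we require $|\nabla H|=1$ on $\partial\Omega$.

In case (P) put $V=0$ and $\chi=1$. In case (M) put $V=-\omega\nabla\delta$ and $\chi=1-\omega$. Here $0\le\omega\le1$ is smooth, equals $1$ near $\partial\Omega$, and is supported in a thin collar where $\nabla\delta\cdot\nabla H>0$. In both cases
\[
\psi:=\chi-V\cdot\nabla H>0\quad\text{on }\overline\Omega.
\]
Let $w$ be small in $C^1(\overline\Omega)$, with $w=0$ on $\partial\Omega$ in case (P). Then $\Phi(x)=x+w(x)V(x)$ is a diffeomorphism of $\overline\Omega$ onto its image. We say that $w$ \emph{describes} the droplet $h$ given by
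\begin{equation}\label{param}
h\circ\Phi=\tilde h:=H+\chi w\quad\text{in }\Omega,\qquad h=0\quad\text{outside }\Phi(\Omega).
\end{equation}
We call $w$ \emph{compatible} if, in addition, $|\nabla h|=1$ on $\partial\Phi(\Omega)$ in case (M). The function $w=0$ is compatible and describes $H$.

\subsection{Main results}
\begin{theorem}\label{thm:local}
Let $d\ge1$, assume \textup{(M)} or \textup{(P)}, and let $H$ be a reference droplet. There are $T,\eps>0$ such that the following holds for every compatible $w_0$ with $\|w_0\|_{X^\sigma}<\eps$.
\begin{enumerate}
\item There is exactly one regular solution $h$ on $[0,T]$ whose initial value is described by $w_0$.
\item The droplet $h(t)$ is described by a function $w(t)$, and any two such solutions satisfy
\begin{equation}\label{lip}
\sup_{t\le T}\|w(t)-\bar w(t)\|_{X^\sigma}\le N\|w_0-\bar w_0\|_{X^\sigma}.
\end{equation}
\item In case \textup{(M)}, the set $\{(t,x):0<t<T,\ x\in\partial\Omega(t)\}$ is a real analytic hypersurface. The outward normal velocity of $\partial\Omega(t)$ is the boundary limit of $-h^{n-1}\nabla\Delta h\cdot\nabla h/|\nabla h|$.
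\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:stab}
In case \textup{(M)} let $\Omega=B_1$ and $H=(1-|x|^2)/2$. In case \textup{(P)} let $\Omega$ be connected and let $H$ be a positive multiple of its torsion function. There are $\eps,c,N>0$ such that, for every compatible $w_0$ with $\|w_0\|_{X^\sigma}<\eps$, the regular solution exists and is unique for all $t\geq0$. Moreover,
\[
\|w(t)-w_\infty\|_{X^\sigma}\le Ne^{-ct}\|w_0\|_{X^\sigma},
\]
where $w_\infty$ describes an equilibrium.
\end{theorem}

Theorem \ref{thm:demo} follows from these results. For its local part, take $H=h_0$ and $w_0=0$.

\begin{remark}
The restriction $n<3$ in (M) is the classical no-slip obstruction to contact-line motion \cite{HS}. By Theorem \ref{thm:local}(3), $|\nabla\Delta h|\gtrsim h^{1-n}$ wherever the contact line moves. For such solutions the bounds in Definition \ref{def:reg} therefore fail when $\sigma>4-n$. Uniqueness is asserted among regular solutions, not among weak solutions.
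\end{remark}

\section{Preliminaries}\label{sec:pre}
We use without further comment the interior $W^{1,4}_p$ and Schauder estimates for uniformly parabolic fourth-order equations, including their versions up to the initial time \cite{Sol}. The symbol $o(1)$ denotes a quantity that tends to zero with $T$ and does not depend on the functions being estimated.

\subsection{Embeddings}
\begin{lemma}\label{lem:emb}
Let $\|w\|_{E_T}\le1$, $Q=Q(z)$, $r=\delta(x)$, and $0\le k\le3$.
\begin{enumerate}
\item There is a polynomial $P=P(x)$ of degree at most two, independent of $k$, with $\|D^k(w-P)\|_{\gamma,Q}\le Nr^{\sigma-k}$.
\item We have $\|D^kw\|_{\gamma,Q}\le Nr^{-(k-\sigma)_+}$, and $w,\nabla w$ are continuous up to $\partial\Omega$.
\item For each $\eps>0$ we have $\sup\delta^{\eps+(k-\sigma)_+}|D^kw|=o(1)$. If $w=0$ on $\partial\Omega$, then also $\sup\delta^{\eps-1}|w|=o(1)$.
\end{enumerate}
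The constant $N$ does not depend on $T\le1$.
\end{lemma}
\begin{proof}
Poincar\'e's inequality gives $P$ with $\|w-P\|_{p,Q}\le Nr^\sigma$. Rescale $Q$ to unit size and apply the parabolic Sobolev embedding, noting that $\gamma<1-(d+4)/p$. This proves (1), and in particular $|D^3w|\le N\delta^{\sigma-3}$.

On compact subsets of $\Omega$, the identity $w=\int_0^tw_t$ controls $w$, and hence $D^kw$. Integrating along the normals gives $|D^kw|\le N\delta^{-(k-\sigma)_+}$ and a uniform H\"older modulus for $\nabla w(t,\cdot)$. Together with (1), this gives (2).

For (3), the factor $\delta^\eps$ is small near $\partial\Omega$. Away from $\partial\Omega$, the function $D^kw$ is H\"older continuous in $t$ and vanishes at $t=0$.
\end{proof}

We call a linear operator $E_T^0\to F_T$ \emph{negligible} if its norm is $o(1)$. By Lemma \ref{lem:emb}(3), the operator $bD^k$ with $k\le3$ is negligible if
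\begin{equation}\label{negl}
|b|\le N\delta^{\sigma-\beta+(k-\sigma)_++\eps}\quad\text{for some }\eps>0.
\end{equation}
Examples are $\delta^nD^3$, and $\delta^{n-1}D^k$ for $k\le2$.

\subsection{Lifting of boundary data}
This subsection concerns case (M). Let $G$ be the space of functions $g$ on $(-\infty,T)\times\Omega$ such that
\[
|D^kg|\le N\delta^{-(k+1-\sigma)_+}\ \ (k\le2),\qquad |g(t,x)-g(s,x)|\le N\delta^{\sigma-1}\ \ (|t-s|\le\delta^\beta).
\]
The norm of $g$ is the least such $N$. Since $2(2-\sigma)_+\le3-\sigma$, the space $G$ is a Banach algebra, up to a constant factor in the norm. By Lemma \ref{lem:emb}, $w$ and $\nabla w$ belong to $G$ if $w\in E_T$. The same is true if $w=w(x)$ and $|w|_\sigma<\infty$.

\begin{lemma}\label{lem:lift}
There is a linear operator $\cE$ on $G$ with $\partial_\nu\cE g=g$ on $\partial\Omega$. It maps functions vanishing for $t\le0$ into $E_T$, and time-independent functions into $X^\sigma$. Both bounds are independent of $T$.
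\end{lemma}
\begin{proof}
Let $\tilde\delta\in C^\infty(\overline\Omega)$ be positive in $\Omega$ and equal to $\delta$ near $\partial\Omega$. Let $\varrho=c\tilde\delta$, with $c$ so small that $\varrho\le\delta/8$. Take $\varphi\in C_c^\infty((0,1)\times B_1)$ with integral one and even in its second variable. Put
\[
\bar g(t,x)=\iint g\big(t-\tau\varrho(x)^\beta,x+\varrho(x)\xi\big)\varphi(\tau,\xi)\,d\tau\,d\xi,\qquad\cE g=-\tilde\delta\bar g.
\]
Let $\|g\|_G\le1$. On $Q(z)$, the function $g$ differs from an affine function of $x$ by at most $N\delta^{\sigma-1}$. The averaging reproduces affine functions. Differentiating its kernel therefore gives
\[
|\bar g_t|\le N\delta^{\sigma-1-\beta},\qquad|D^k\bar g|\le N\delta^{-(k+1-\sigma)_+}\quad(k\le5).
\]
The bounds on $\cE g$ follow. At $\partial\Omega$ we have $\bar g-g\to0$ and $\delta\nabla\bar g\to0$, so $\partial_\nu\cE g=g$.
\end{proof}

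\subsection{Weighted inequalities}
In the half space we write $x=(x',y)$ with $y>0$. Put $a=n/3$ if $n<3$, and $a=n/2$ if $3\le n<4$. Then
\[
(n-2)_+<a<\min\{n,1+\ell\},\qquad a\neq1.
\]
Let $q$ and $v$ vanish outside a fixed ball, with $v\in H^1(\bR^d_+)$, and with $v=0$ on $\{y=0\}$ in case (P). Hardy's inequalities give
\begin{gather}
\int y^bq^2\le N\int y^n|\nabla q|^2\qquad(b>-1,\ b\ge n-2),\label{H1}\\
\int y^{-a}v^2\le N\int|\nabla v|^2.\label{H2}
\end{gather}
We also use their localized forms, which contain an additional lower-order term. If $v$ satisfies \eqref{bc} in the weak sense, then
\begin{equation}\label{H3}
\int y^a|D^2v|^2\le N\int y^a|\Delta v|^2.
\end{equation}
For $a<1$, this follows by even or odd reflection, since $|y|^a$ is an $A_2$ weight \cite{CF}. For $1<a<2$, which occurs only in case (P), it is Krylov's estimate for the Dirichlet Laplacian \cite{Kr}. To apply that estimate, approximate $\Delta v$ in $L_2(y^a)$ by test functions. The gradients of their Dirichlet potentials converge to $\nabla v$ in $L_2$ by Hardy's inequality.

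\section{The model equation}\label{sec:flat}
Let $\Sigma=(\bR/40\mathbb Z)^{d-1}\times(0,20)$ and
\[
\cL^\flat u=u_t+\dv(y^n\nabla\Delta u).
\]
In this section the cylinders and spaces are defined with $y$ in place of $\delta$. Our goal is the following result.

\begin{theorem}\label{thm:flat}
There is a linear operator $\cR^\flat$, defined on the functions $f\in F_T$ supported in $\{y<1\}$, with the following properties. The function $u=\cR^\flat f$ vanishes for $t\le0$, solves $\cL^\flat u=f$, satisfies \eqref{bc} on $\{y=0\}$, and obeys
\begin{equation}\label{flatest}
[u]_{Q(z)}\le N\|f\|_{F_T}\qquad\text{whenever }y\le1.
\end{equation}
Here $N$ is independent of $T\le1$. Moreover, $\cR^\flat\cL^\flat w=w$ for all $w\in E^0_T$ supported in $\{y<1\}$.
\end{theorem}

\subsection{Energy solutions}
Let $\cH=H^1(\Sigma)$ in case (M) and $\cH=H^1_0(\Sigma)$ in case (P). Let $W$ be the space of functions $q$ with $y^{a/2}q,\ y^{n/2}\nabla q\in L_2(\Sigma)$. Smooth functions are dense in $W$, as one sees by translating in $y$ and mollifying. By \eqref{H2}, $\cH\subset W\subset\cH^*$.

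Let $\cV$ consist of those $u\in\cH$ whose weak Laplacian, as an element of $\cH^*$, belongs to $W$. Then $\cV$ is dense in $\cH$, and $1-\Delta:\cV\to W$ is an isomorphism.

\begin{lemma}\label{lem:energy}
For $g\in L_2(0,T;W^*)$ there is a unique $u\in L_2(0,T;\cV)$ with $u_t\in L_2(0,T;W^*)$, $u(0)=0$, and
\begin{equation}\label{weak}
\langle u_t,\phi\rangle=\int y^n\nabla\Delta u\cdot\nabla\phi+\langle g,\phi\rangle\qquad(\phi\in W).
\end{equation}
It satisfies $\|u\|_{L_2(\cV)}\le N\|g\|_{L_2(W^*)}$. If $\langle g,\phi\rangle=-\int F\cdot\nabla\phi$, then
\begin{equation}\label{energy}
\sup_t\int|\nabla u|^2+\iint y^n|\nabla\Delta u|^2\le N\iint y^{-n}|F|^2.
\end{equation}
\end{lemma}
\begin{proof}
Substitute $\phi=(1-\Delta)v$ with $v\in\cV$. Then \eqref{weak} is an abstract parabolic equation in the triple $\cV\subset\cH\subset\cV^*$, with the bounded form
\[
\mathfrak a(u,v)=\int y^n\nabla\Delta u\cdot\nabla(\Delta v-v).
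\]
By \eqref{H1} and Poincar\'e's inequality, $\mathfrak a(u,u)\ge c\|u\|_\cV^2-N\|u\|_\cH^2$. Lions' theorem for such forms \cite[Chapter 3]{LM} gives existence, uniqueness, and the first bound. Taking $\phi=-\Delta u$ gives \eqref{energy}.
\end{proof}

We call $u$ the \emph{energy solution} with source $g$, and extend it by zero to $t<0$.

\subsection{Boundary estimates for homogeneous equations}
Let $C_R=(-R^\beta,0)\times B_R'\times(0,R)$, and put
\[
I(R)^2=\int_{C_R}\big(u^2+|\nabla u|^2+y^a|D^2u|^2\big),\qquad J(R)^2=\int_{C_R}y^n|\nabla\Delta u|^2.
\]
We call $u$ a \emph{homogeneous solution} in $C_R$ if $I(R)+J(R)<\infty$, condition \eqref{bc} holds on $\{y=0\}$, and
\[
\iint\big(u\phi_t+y^n\nabla\Delta u\cdot\nabla\phi\big)=0
\]
for all $\phi\in C_c^\infty((-R^\beta,0)\times B_R'\times[0,R))$. By \eqref{H3}, an energy solution is a homogeneous solution in any such cylinder in which its source vanishes. This notion is invariant under $(t,x)\mapsto(s^\beta t,sx)$.

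\begin{lemma}\label{lem:cacc}
Let $u$ be a homogeneous solution in $C_1$. For every $K\ge0$ and $1/2\le r<R\le1$,
\[
I(r)+J(r)\le N(K,R-r)\,\|y^Ku\|_{L_2(C_R)}.
\]
\end{lemma}
\begin{proof}
By mollification we may assume that $u$ is smooth in $(t,x')$. Put $\theta=R-r$. Let $\zeta$ be a cutoff function equal to $1$ on $C_r$, vanishing outside $C_R$ for $t\leq 0$, and independent of $y$ near $y=0$. Put $v=\zeta u$ and $q=\Delta v$.

\emph{Step 1: interpolation.} Fix $t$, and let $\mathcal A=\|y^{n/2}\nabla q\|$, where $\|\cdot\|$ is the $L_2$ norm in $x$. From $\|\nabla v\|^2=-\int vq$ and \eqref{H1}--\eqref{H3},
\begin{equation}\label{int0}
\|v\|+\|\nabla v\|+\|y^{a/2}D^2v\|\le N\|y^{a/2}q\|\le N\mathcal A.
\end{equation}
Two integrations by parts give
\begin{align*}
\int y^{K+1}|\nabla v|^2&=-\int v\big(y^{K+1}q+(K+1)y^Kv_y\big)\le N\mathcal A\,\|y^Kv\|,\\
\int y^{K+3}q^2&=-\int\nabla v\cdot\nabla(y^{K+3}q)\le N\mathcal A\,\|y^{(K+1)/2}\nabla v\|.
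\end{align*}
By \eqref{H1}, also $\int y^{(n-2)_+}q^2\le N\mathcal A^2$. Since $(n-2)_+<a<K+3$, H\"older's inequality yields
\[
\|y^{a/2}q\|\le N\mathcal A^{1-\vartheta}\|y^Kv\|^\vartheta
\]
for some $\vartheta\in(0,1)$. The $L_2$ norm of $\mathcal A$ in time is at most $N\theta^{-N}(I(R)+J(R))$. Hence, by \eqref{int0} and Young's inequality, for $0<\eps<1$,
\begin{equation}\label{int1}
I(r)\le\eps\big(I(R)+J(R)\big)+N(\eps\theta)^{-N}\|y^Ku\|_{L_2(C_R)}.
\end{equation}

\emph{Step 2: energy.} By density we may test the equation with $-\zeta q$. Put $\Gamma=\nabla q-\zeta\nabla\Delta u$, which involves at most two derivatives of $u$. We obtain
\[
\frac12\frac d{dt}\|\nabla v\|^2+\mathcal A^2=\int y^n\Gamma\cdot\nabla q-\int y^nq\,\nabla\zeta\cdot\nabla\Delta u-\int\zeta_tuq.
\]
Integrate in time, use $a<n$, and apply \eqref{H2} to the last term. This gives
\[
J(r)^2\le\int\mathcal A^2\,dt\le N\theta^{-N}I(R)\big(I(R)+J(R)\big).
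\]
Therefore $J(r)\le\frac14J(R)+N\theta^{-N}I(R)$.

Apply this on the radii $r,(r+R)/2$, and apply \eqref{int1} on the radii $(r+R)/2,R$, with $\eps$ a small multiple of a power of $\theta$. The result is
\[
I(r)+J(r)\le\tfrac12\big(I(R)+J(R)\big)+N\theta^{-N}\|y^Ku\|_{L_2(C_R)}.
\]
The standard iteration lemma \cite[Lemma V.3.1]{Gia} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:hom}
If $u$ is a homogeneous solution in $C_R$, then in $C_{R/2}$
\[
y^\beta|u_t|+y^3|D^3u|+y^4|D^4u|\le N\Big(\frac yR\Big)^{\sigma^*}\Big(\fint_{C_R}u^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Normalize so that $R=1$ and $\|u\|_{L_2(C_1)}=1$. Let $v$ denote any of the derivatives $\partial_t^jD_{x'}^ku$, and let $q=\Delta v$. The constants below depend on $j$ and $k$.

\emph{Step 1: tangential regularity.} On a cylinder of width comparable to $y$ and duration comparable to $y^\beta$, the equation becomes uniformly parabolic after rescaling. Summing the interior estimates over such cylinders gives
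\[
\|y^{j\beta+k}v\|_{L_2(C_{7/8})}\le N.
\]
Apply Lemma \ref{lem:cacc}, with $K=j\beta+k$, to mollifications of $v$. It shows that $v$ is a homogeneous solution in $C_{3/4}$ with $I(3/4)+J(3/4)\le N$. This holds for all $j$ and $k$. The Sobolev embedding in $(t,x')$ then gives, for each $(t,x')$ in the base of $C_{1/2}$,
\begin{equation}\label{slice}
\int_0^{3/4}\big(v^2+v_y^2+y^av_{yy}^2+y^nq_y^2\big)\,dy\le N.
\end{equation}

\emph{Step 2: the normal direction.} The test functions need not vanish at $y=0$, so the weak formulation gives
\[
y^nq_y=-\int_0^y\big(v_t+\tau^n\Delta_{x'}q\big)\,d\tau.
\]
Consequently, if all the functions $v$ satisfy $|v|\le Ny^s$ for some $s\in[0,1]$, then \eqref{slice} and the Cauchy--Schwarz inequality give
\begin{equation}\label{ode}
|q_y|\le N\big(y^{1+s-n}+y^{(1-a)/2}\big).
\end{equation}

We claim that one can take $s=\ell$. In case (M) this follows from \eqref{slice}. In case (P) with $n<3$ it also does, because $a<1$ makes $v_y$ bounded. In case (P) with $n\ge3$, \eqref{slice} gives $s=1/2$, and the first term in \eqref{ode} dominates. Integrate \eqref{ode} three times, using $v_{yy}=q-\Delta_{x'}v$ and $v|_{y=0}=0$. This gives $|v|\le N(y+y^{s+\beta/2})$, where the loss of $\beta/2$ absorbs any logarithms. After finitely many steps we reach $s=1$.

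With $s=\ell$, \eqref{ode} gives $|q_y|\le Ny^{\sigma^*-3}$. By integration, $q$, $v_{yy}$, and $v_y$ obey the same bound. Hence so does $v_{yyy}=q_y-\Delta_{x'}v_y$. Finally,
\[
q_{yy}=-\frac nyq_y-y^{-n}v_t-\Delta_{x'}q
\]
shows that $|v_{yyyy}|\le Ny^{\sigma^*-4}$. Since $|u_t|\le Ny^\ell\le Ny^{\sigma^*-\beta}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}
Let $\|f\|_{F_T}=1$. Because $\sigma>\sigma_*$, we can choose $s$ with
\[
2(\beta-\sigma)-1<s<\min\{1,2-n\}.
\]
Let $C$ be a translate of $C_R$ in $(t,x')$, with $R\le8$ and $C\subset\{t\le T\}$. Covering the dyadic layers of $C$ by cylinders $Q(z)$, we find
\[
\int_Cy^sf^2\le NR^{d+s+2\sigma-\beta}.
\]
By \eqref{H1} with $b=-s$, it follows that $\|f\|_{L_2(W^*)}\le N$. We define $u=\cR^\flat f$ to be the energy solution with source $f$.

To pass to divergence form, put $F=e_d\int_0^yf\,d\tau$. In $C$ we have $|F|^2\le Ny^{1-s}\int_0^R\tau^sf^2\,d\tau$. Therefore
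\begin{equation}\label{Fbound}
\int_Cy^{-n}|F|^2\le NR^{d+2\sigma-2}.
\end{equation}

Fix $z=(t_0,x_0',r)$ with $r\le1$, and consider only times $t\le t_0$. Put $R_j=2^{j+2}r$, and let $m$ be the first index with $R_m\ge4$. Let $C^j$ be the translate of $C_{R_j}$ to $(t_0,x_0')$, and let $C^{-1}=\emptyset$. For $0\le j\le m$, let $u_j$ be the energy solution with source
\[
\phi\mapsto-\int F_j\cdot\nabla\phi,\qquad F_j=F\mathbf 1_{C^j\setminus C^{j-1}}.
\]
Put $u_\infty=u-\sum_{j=0}^mu_j$. Then $\cL^\flat u_0=f$ in $C^0$. For $j\ge1$, the function $u_j$ is a homogeneous solution in $C^{j-1}$. The function $u_\infty$ is a homogeneous solution in $C^m$, and $\|u_\infty\|_{L_2}\le N$ by Lemma \ref{lem:energy} and \eqref{Fbound}.

By \eqref{energy} and \eqref{Fbound},
\[
\sup_t\int|\nabla u_j|^2+\iint y^n|\nabla\Delta u_j|^2\le NR_j^{d+2\sigma-2}.
\]
We claim that there are constants $c_j$, equal to zero in case (P), with
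\begin{equation}\label{piece}
\fint_{C^j}|u_j-c_j|^2\le NR_j^{2\sigma}.
\end{equation}
In case (P) this is Poincar\'e's inequality. In case (M), apply Poincar\'e's inequality with the mean $c(t)=\int u_j\phi$, where $\phi$ is a normalized bump function of width comparable to $R_j$ inside the cross-section of $C^j$. By \eqref{weak}, the oscillation of $c(t)$ over the duration of $C^j$ is at most
\[
NR_j^{-d-1}\int_{C^j}\big(y^n|\nabla\Delta u_j|+|F_j|\big)\le NR_j^\sigma.
\]
This proves \eqref{piece}.

The rescaled interior $W_p^{1,4}$ estimate and \eqref{piece} give $[u_0]_{Q(z)}\le N$. Lemma \ref{lem:hom}, applied to $u_j-c_j$ and to $u_\infty$, gives
\[
[u_j]_{Q(z)}\le N2^{-j(\sigma^*-\sigma)}\quad(1\le j\le m),\qquad[u_\infty]_{Q(z)}\le Nr^{\sigma^*-\sigma}.
\]
Summation proves \eqref{flatest}. By the proof of Lemma \ref{lem:emb}, $u$ and $\nabla u$ are continuous up to $\{y=0\}$, so \eqref{bc} holds pointwise.

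Finally, let $w\in E_T^0$ be supported in $\{y<1\}$. Since $n+2\sigma-6>-1$, we have $w\in L_2(\cV)$. Since $w_t\in F_T$, we have $w_t\in L_2(W^*)$. The flux $y^n\nabla\Delta w$ tends to zero at $y=0$. Thus $w$ satisfies \eqref{weak} with $g=\cL^\flat w$, and uniqueness gives $w=\cR^\flat\cL^\flat w$.\qed

\section{Linear equations in bounded domains}\label{sec:dom}
Let $H$ be a reference droplet, and put $\cL w=w_t+\dv(H^n\nabla\Delta w)$.

\begin{theorem}\label{thm:dom}
There are $T_0,N>0$ such that, for all $T\le T_0$, the operator $\cL:E_T^0\to F_T$ is invertible and $\|\cL^{-1}\|\le N$.
\end{theorem}
\begin{proof}
Cover $\partial\Omega$ by patches of diameter at most $\kappa$, with bounded overlap, centered at points $x_i\in\partial\Omega$, $i\ge1$. In each patch use normal coordinates $(x',y)$ with $y=\delta$, chosen to be isometric at $x_i$.

Take a partition of unity $\zeta_0+\sum_{i\ge1}\zeta_i=1$ with $\zeta_0\in C_c^\infty(\Omega)$ and with $\zeta_i$ supported in the $i$th patch. Take similar cutoff functions $\tilde\zeta_i$ equal to $1$ on the support of $\zeta_i$. We choose all of them constant along the normals near $\partial\Omega$, so that they preserve \eqref{bc}.

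For $i\ge1$ let $\cL_i=\partial_t+|\nabla H(x_i)|^n\dv(y^n\nabla\Delta\,\cdot\,)$ in the $i$th chart. After a rescaling of time, Theorem \ref{thm:flat} provides a solution operator $\cR_i$ whose bound is independent of $i$ and $\kappa$. Let $\cL_0$ be a uniformly parabolic operator on $\bR^d$ that agrees with $\cL$ on the support of $\tilde\zeta_0$. Let $\cR_0$ be its solution operator in $W^{1,4}_p$.

Put $\cR=\sum_i\tilde\zeta_i\cR_i\zeta_i$. Then
\begin{align*}
\cL\cR-\mathrm{Id}&=\sum_i\big([\cL,\tilde\zeta_i]+\tilde\zeta_i(\cL-\cL_i)\big)\cR_i\zeta_i,\\
\cR\cL-\mathrm{Id}&=\sum_i\tilde\zeta_i\cR_i\big((\cL-\cL_i)\zeta_i-[\cL,\zeta_i]\big).
\end{align*}
The commutators consist of terms $O(\delta^n)D^3$ and $O(\delta^{n-1})D^k$ with $k\le2$. They are negligible for fixed $\kappa$.

The terms with $\cL-\cL_0$ vanish. For $i\ge1$, the continuity of $\nabla H$ shows that, on the $i$th patch, $\cL-\cL_i$ is a negligible operator plus
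\[
b_4y^nD^4+b_3y^{n-1}D^3,\qquad|b_3|+|b_4|\le\eps(\kappa),
\]
where $\eps(\kappa)\to0$ as $\kappa\to0$.

By Lemma \ref{lem:emb}(3), multiplication by any of the cutoff functions has norm at most $N+o(1)$ on $E_T$, with $N$ independent of $\kappa$. Each cylinder $Q(z)$ meets a bounded number of patches. Hence both error operators have norm at most $N\eps(\kappa)+o(1)$. Choose first $\kappa$ and then $T_0$ so that these norms are at most $1/2$. Then $\cL$ has a right and a left inverse, bounded uniformly in $T\le T_0$.
\end{proof}

\section{Local solutions}\label{sec:loc}

\subsection{The transformed problem}
In case (M) we consider, more generally, the equation
\begin{equation}\label{tfepar}
h_t-\xi\cdot\nabla h+\lambda\dv(h^n\nabla\Delta h)=0
\end{equation}
with $(\lambda,\xi)$ near $(1,0)$. In case (P) we keep $(\lambda,\xi)=(1,0)$.

Let $w(t,\cdot)$ describe $h(t,\cdot)$ as in \eqref{param}. Put
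\[
A=(D\Phi)^{-\top},\qquad\nabla^w=A\nabla,\qquad\Delta^w=\nabla^w\cdot\nabla^w,\qquad\psi(w)=\chi-V\cdot\nabla^w\tilde h.
\]
Then $(D^kh)\circ\Phi=(\nabla^w)^k\tilde h$ and $h_t\circ\Phi=\psi(w)w_t$. So \eqref{tfepar} becomes $\cP(w)=0$, where
\[
\cP(w)=\psi(w)w_t-\xi\cdot\nabla^w\tilde h+\lambda\big(\tilde h^n(\Delta^w)^2\tilde h+n\tilde h^{n-1}\nabla^w\tilde h\cdot\nabla^w\Delta^w\tilde h\big).
\]
By the chain rule and induction, for $k=2,3,4$,
\begin{equation}\label{chain}
(\nabla^w)^k\tilde h=A^{\otimes k}\big(\psi(w)D^kw+D^kH\big)+R_k.
\end{equation}
Here $R_k$ is a finite sum of terms
\[
\Gamma\prod_iD^{k_i}f_i,\qquad f_i\in\{w,H\},\quad2\le k_i\le k-1,\quad\sum_i(k_i-1)\le k-1.
\]
The product may be empty, and $\Gamma$ is a rational function of $(w,\nabla w,\nabla H)$ with coefficients smooth in $x$. Distinguishing whether none, one, or several of the $k_i$ exceed $\sigma$, we find for $k=3,4$ that
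\begin{equation}\label{gain}
\sum_i(k_i-\sigma)_+\le k-\sigma-\eps_0,\qquad\eps_0=\min\{1,\sigma-1,3-\sigma\}>0.
\end{equation}

In case (M) we have $\nabla h\circ\Phi=-AV$ on $\partial\Omega$. Near $\partial\Omega$ we have $|V|=1$, and hence
\[
AV\cdot AV=1-2V\cdot\nabla w+O(|w|^2+|\nabla w|^2).
\]
So the angle condition takes the form
\begin{equation}\label{nbc}
\partial_\nu w=\cN(w)\quad\text{on }\partial\Omega.
\end{equation}
Here $\cN(w)$ is $V\cdot\nabla w+\frac12(AV\cdot AV-1)$ times a cutoff function supported in $\{\omega=1\}$ and equal to $1$ near $\partial\Omega$. It is a convergent power series in $(w,\nabla w)\in G$ that starts with quadratic terms.

In case (P) we set $\cE=\cN=0$ and consider only functions that vanish on $\partial\Omega$.

\subsection{The fixed point}
We allow complex values, with dot products extended bilinearly. Write $\pi=(w_0,\lambda,\xi)$ and $\pi_0=(0,1,0)$, and measure $w_0$ by $|w_0|_\sigma$.

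\begin{proposition}\label{prop:fix}
There are $\eps_1,\eps_2,T_1>0$ with the following property. If $T\le T_1$ and $|\pi-\pi_0|<\eps_2$, then there is exactly one $u$ with $\|u\|_{E_T}\le\eps_1$ such that $w=w_0+u$ satisfies $\cP(w)=0$ for $t>0$ and, in case \textup{(M)},
\begin{equation}\label{nbc2}
\partial_\nu w-\cN(w)=\partial_\nu w_0-\cN(w_0)\quad\text{on }\partial\Omega.
\end{equation}
The map $\pi\mapsto u$ is holomorphic, and $u$ is real for real $\pi$.
\end{proposition}
\begin{proof}
Write $\tilde h=H(1+\chi w/H)$, and note that $|\chi w/H|\le N\|w\|_{C^1}$. By Lemma \ref{lem:emb}, \eqref{chain}, and \eqref{gain}, the map
\[
(u,\pi)\mapsto\cP(u,\pi):=\mathbf 1_{t>0}\cP(w_0+u)\in F_T
\]
is holomorphic and bounded on a ball about $(0,\pi_0)$, uniformly in $T\le1$. For the term with $\xi$ we use that $\sigma<\beta$ in case (M). Since $H\in X^{\sigma'}$,
\begin{equation}\label{small}
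\|\cP(0,\pi_0)\|_{F_T}\le N\sup_{0<r\le N}r^{\sigma'-\sigma}\min\{1,Tr^{-\beta}\}^{1/p}=o(1).
\end{equation}

Let $\Lambda=D_u\cP(0,\pi_0)$. The terms $D^kw$ in \eqref{chain}, together with the time derivative, contribute $\psi\cL$ to $\Lambda$. The contributions of $R_3$ and $R_4$ satisfy \eqref{negl} by \eqref{gain}. The remaining terms contain $D^3H$ or $D^4H$ and are bounded by
\[
N\delta^{\sigma'-\beta}\big(|u|+|\nabla u|+\chi|u|/\delta\big).
\]
They are negligible by Lemma \ref{lem:emb}(3). By Theorem \ref{thm:dom}, the restriction $\Lambda_0$ of $\Lambda$ to $E_T^0$ is therefore invertible for small $T$, with a uniform bound.

Put $g=\cE[\cN(w_0+u)-\cN(w_0)]\in E_T$ and
\[
\mathcal G(u,\pi)=g+\Lambda_0^{-1}\big(\Lambda(u-g)-\cP(u,\pi)\big).
\]
Then $u=\mathcal G(u,\pi)$ if and only if $u-g\in E_T^0$ and $\cP(u,\pi)=0$. In case (M), the first of these conditions is \eqref{nbc2}.

The map $\mathcal G$ is holomorphic and uniformly bounded near $(0,\pi_0)$, and $D_u\mathcal G(0,\pi_0)=0$. Cauchy's estimates and \eqref{small} give
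\[
\|D_u\mathcal G\|\le N(\|u\|_{E_T}+|\pi-\pi_0|),\qquad\|\mathcal G(0,\pi)\|_{E_T}\le o(1)+N|\pi-\pi_0|.
\]
Choose $\eps_1$, and then $\eps_2$ and $T_1$, so that $\mathcal G(\cdot,\pi)$ is a contraction of the ball of radius $\eps_1$. The remaining assertions follow from the convergence of the iterates.
\end{proof}

\begin{lemma}\label{lem:sch}
In Proposition \ref{prop:fix}, assume also that $\|w_0\|_{X^\sigma}<\eps_2$. Then, on $Q^+=Q(z)\cap\{t\ge0\}$ and with $r=\delta(x)$,
\begin{equation}\label{sch}
r^\beta\|w_t\|_{\gamma,Q^+}+r^4\|D^4w\|_{\gamma,Q^+}\le Nr^\sigma.
\end{equation}
The maps $\pi\mapsto w(t)\in X^\sigma$ are holomorphic and bounded, uniformly in $t$.
\end{lemma}
\begin{proof}
Dividing by $\psi(w)$ and using \eqref{chain}, we write the equation as
\[
w_t+\lambda\tilde h^nb_{ij}b_{kl}D_{ijkl}w=f,\qquad b=A^\top A.
\]
The function $f$ involves at most three derivatives of $w$ and at most four of $H$. By Lemma \ref{lem:emb}(2) and \eqref{gain}, the functions $r^{-n}\tilde h^n$, $b$, and $r^{\beta-\sigma}f$ have bounded norms $\|\cdot\|_{\gamma}$ on a slight enlargement of $Q^+$. By Lemma \ref{lem:emb}(1), $w$ differs there from a time-independent quadratic polynomial by $O(r^\sigma)$. Subtract this polynomial and rescale. The Schauder estimate then gives \eqref{sch}.

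Thus $w(t)$ is bounded in $X^\sigma$, and its point values are holomorphic in $\pi$. The unit ball of $X^\sigma$ is closed under pointwise limits. Cauchy's formula therefore bounds the Taylor coefficients in $X^\sigma$, which gives holomorphy.
\end{proof}

\subsection{Uniqueness}
Fix an admissible $\sigma_0<\sigma$. Let $\eps_3$ be the number $\eps_2$ of Proposition \ref{prop:fix} for the exponent $\sigma_0$.

\begin{lemma}\label{lem:uniq}
Let $h^1,h^2$ be regular solutions on $[0,T]$ with the same initial value. Suppose that $h^1(t)$ is described by $w^1(t)$, with $|w^1(t)|_{\sigma_0}<\eps_3$ for all $t$. Then $h^1=h^2$.
\end{lemma}
\begin{proof}
Suppose that the solutions agree on $[0,t_0]$, where $t_0<T$. It suffices to show that they agree slightly beyond $t_0$.

For $t$ close to $t_0$, the droplet $h^2(t)$ is described by a function $w^2(t)$ with $w^2(t_0)=w^1(t_0)$. In case (P), $w^2=h^2-H$. In case (M), solve
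\[
\hat h^2(t,x+sV(x))=H(x)+s\chi(x)
\]
for $s$ near $w^1(t_0,x)$. This is possible because the $s$-derivative of the difference of the two sides is $-\psi(w^1)\ne0$ at $t=t_0$. The resulting $w^2(t)$ is continuous in $t$ with values in $C^1(\overline\Omega)$. No new component of $\{h^2>0\}$ can appear, since $\nabla\hat h^2\neq0$ on $\{\hat h^2=0\}$.

Solving \eqref{chain} for $D^kw$ successively, and then using the equation, we obtain for $j=1,2$
\[
|D^kw^j|\le N\delta^{-(k-\sigma)_+}\quad(k\le4),\qquad|w^j_t|\le N\delta^{\sigma-\beta}.
\]
Put $u^j(t)=\mathbf 1_{t>0}\big(w^j(t_0+t)-w^1(t_0)\big)$. As in \eqref{small}, $\|u^j\|_{E^{\sigma_0}_\tau}\to0$ as $\tau\to0$. Proposition \ref{prop:fix}, with the exponent $\sigma_0$ and $w_0=w^1(t_0)$, gives $u^1=u^2$ for small $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
Let $w_0$ be compatible and small in $X^\sigma$, and let $(\lambda,\xi)$ be real and close to $(1,0)$. Let $w_{\lambda,\xi}$ be given by Proposition \ref{prop:fix} on $[0,T_1]$, and let $h_{\lambda,\xi}$ be the droplet it describes. In case (M), \eqref{nbc2} reduces to \eqref{nbc}.

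By Lemma \ref{lem:sch} and \eqref{chain}, $h_{\lambda,\xi}$ is a regular solution of \eqref{tfepar}. To obtain the function $\hat h$, extend $H$ and $w(t)$ across $\partial\Omega$ by a fixed $C^1$ extension operator, use \eqref{param}, and patch with the constant $-1$ away from the droplet. Put $w=w_{1,0}$ and $h=h_{1,0}$. Estimate \eqref{lip} follows from Lemma \ref{lem:sch} and Cauchy's estimates.

If $w_0=0$, then $\|w\|_{E_T^{\sigma_0}}=o(1)$, by the argument for \eqref{small}. Lemma \ref{lem:emb} and \eqref{sch} then give $\sup_{t\le T}|w(t)|_{\sigma_0}=o(1)$. In view of \eqref{lip}, we can choose $T\le T_1/2$ and $\eps$ so that Lemma \ref{lem:uniq} applies whenever $\|w_0\|_{X^\sigma}<\eps$. This proves (1) and (2).

We now prove (3). The function $h_{\lambda,\xi}(t/\lambda,x-t\xi/\lambda)$ is a regular solution of \eqref{tfe} with the same initial value as $h$. By uniqueness,
\begin{equation}\label{trick}
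h_{\lambda,\xi}(t,x)=h(\lambda t,x+t\xi)\qquad(\lambda t\le T).
\end{equation}
Fix $t_0\in(0,T)$ and a point of $\partial\Omega$. We may assume that this point is the origin and that $\nu(0)=-e_d$. For small $s\ge0$, the map $s\mapsto\eta=H(se_d)$ is a $C^1$ change of variable. For $(t,x')$ near $(t_0,0)$, define
\[
Z(t,x',\eta)=s-w_{\lambda,\xi}(t_0,se_d),\qquad\lambda=t/t_0,\quad\xi=(x'/t_0,0).
\]
By \eqref{param} and \eqref{trick}, $h(t,x',Z(t,x',\eta))=\eta$. The function $Z$ is analytic in $(t,x')$ with values in $C^1([0,\eta_0])$. Since $D_d\hat h>0$ near the point in question, the contact line there is the graph $x_d=Z(t,x',0)$. It is therefore real analytic.

Let $\mathbf j=(\mathbf j',\mathbf j_d)$ be the flux $h^n\nabla\Delta h$, evaluated at $(t,x',Z)$. It equals $\tilde h^n\nabla^w\Delta^w\tilde h$ at $(t_0,se_d)$, computed with $w_{\lambda,\xi}$. This expression is holomorphic in $(\lambda,\xi)$ and bounded by $N\eta^{n+\sigma-3}$. By Cauchy's estimates, $\mathbf j$ and $\nabla_{x'}\mathbf j$ tend to zero uniformly as $\eta\to0$. In the variables $(t,x',\eta)$, the equation reads
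\[
Z_t=\partial_\eta\big(\mathbf j_d-\nabla_{x'}Z\cdot\mathbf j'\big)+\nabla_{x'}\cdot(Z_\eta\,\mathbf j').
\]
Integration in $\eta$ gives
\[
\eta^{-1}\big(\mathbf j_d-\nabla_{x'}Z\cdot\mathbf j'\big)\to Z_t(t,x',0)\qquad\text{as }\eta\to0.
\]
Dividing by $-(1+|\nabla_{x'}Z|^2)^{1/2}$, we obtain the formula for the normal velocity.\qed

\section{Stability of equilibria}\label{sec:stab}
Let $H$ be as in Theorem \ref{thm:stab}. Fix $T$ as in Theorem \ref{thm:local}, and write $\|\cdot\|=\|\cdot\|_{X^\sigma}$.

The map $\mathcal K(w)=w-\cE\cN(w)$ is holomorphic near $0\in X^\sigma$, and $D\mathcal K(0)=\mathrm{Id}$. It identifies the small compatible functions with a neighborhood of $0$ in the real space $X_0$. In this chart, the map $w_0\mapsto w(T)$ becomes a map $\mathcal F$ from a neighborhood of $0$ in $X_0$ into $X_0$. By Lemma \ref{lem:sch}, $\mathcal F$ is analytic, and $\mathcal F(0)=0$. Put $S=D\mathcal F(0)$.

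The droplet described by $\eps w$ equals $H+\eps\psi w+o(\eps)$ inside $\Omega$, and $\nabla\Delta H=0$. Hence $S^kv=w(kT)$, where $w(0)=v$ and $U=\psi w$ solves
\begin{equation}\label{lin}
U_t+\dv(H^n\nabla\Delta U)=0.
\end{equation}
In case (M) we have $\psi=|x|$ near $\partial B_1$, so the boundary condition is $\partial_\nu U=U$. In case (P) it is $U=0$. By Lemma \ref{lem:sch} and Cauchy's estimates,
\begin{equation}\label{linb}
\sup_{t\le T}\Big(\|w(t)\|+\sup\delta^{\beta-\sigma}|w_t|\Big)\le N\|v\|.
\end{equation}

Let $\mathcal Z\subset X_0$ be the set of $w$ such that $\psi w$ lies in
\[
\operatorname{span}\{x_1,\dots,x_d,1+|x|^2\}\ \text{ in case (M)},\qquad\operatorname{span}\{H\}\ \text{ in case (P)}.
\]
Its elements are stationary solutions of \eqref{lin}. Differentiating the family of equilibria shows that $\mathcal Z$ is the tangent space of that family at $H$.

\subsection{Decay for the linearized equation}
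\begin{lemma}\label{lem:lin}
There is a bounded projection $\Pi$ of $X_0$ onto $\mathcal Z$ such that $S^k\to\Pi$ in operator norm.
\end{lemma}
\begin{proof}
\emph{Step 1: energy identity.} Put
\[
\cQ(U)=\int_\Omega|\nabla U|^2-\int_{\partial\Omega}U^2=-\int_\Omega U\Delta U,\qquad\mathcal D(U)=\int_\Omega H^n|\nabla\Delta U|^2.
\]
Since $\sigma>\sigma_*$, the bounds \eqref{linb} provide an integrable majorant for $U_t\Delta U$. They also show that $H^n\nabla\Delta U$ and $H^n\Delta U\,\nabla\Delta U$ vanish at $\partial\Omega$. Therefore
\begin{equation}\label{diss}
\frac d{dt}\int U=0,\qquad\frac d{dt}\cQ(U)=-2\mathcal D(U).
\end{equation}
After subtracting an element of $\mathcal Z$ from $v$, we may assume that $\int U=0$.

\emph{Step 2: coercivity.} We claim that
\begin{equation}\label{coer}
\|U-b\cdot x\|_{H^1}^2\le N\cQ(U)
\end{equation}
for some $b\in\bR^d$, with $b=0$ in case (P). In case (P) this is Poincar\'e's inequality.

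In case (M), write $U=U_0+c+b\cdot x+U_2$. Here $U_0\in H^1_0(B_1)$, and $U_2$ is a sum of homogeneous harmonic polynomials of degree at least two. Then
\[
\cQ(U)=\int|\nabla U_0|^2-d|B_1|c^2+\cQ(U_2),\qquad\cQ(U_2)\ge\frac12\int|\nabla U_2|^2.
\]
The zero mean condition gives $c|B_1|=-\int U_0=d^{-1}\int x\cdot\nabla U_0$. Hence
\[
d|B_1|c^2\le\frac1{d+2}\int|\nabla U_0|^2,
\]
and \eqref{coer} follows.

\emph{Step 3: decay in $L_2$.} We have $\cQ(U)=\cQ(U-b\cdot x)$, and $U-b\cdot x$ has mean zero. So, for every constant $c'$,
\[
\cQ(U)=-\int(U-b\cdot x)(\Delta U-c').
\]
Choose $c'$ to be the mean of $\Delta U$ over an interior ball. The localized forms of \eqref{H1} and \eqref{H2}, together with Poincar\'e's inequality and \eqref{coer}, give $\cQ\le N\cQ^{1/2}\mathcal D^{1/2}$. By \eqref{diss}, both $\cQ(U(t))$ and $\int_t^\infty\mathcal D$ decay exponentially.

In case (M) we also have $|\frac d{dt}\int Ux_i|\le N\mathcal D^{1/2}$, so the first moments converge exponentially. Restoring the element subtracted in Step 1, we obtain in both cases a limit $\Pi v\in\mathcal Z$ with
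\begin{equation}\label{L2dec}
\|w(t)-\Pi v\|_{L_2}\le Ne^{-ct}\|v\|.
\end{equation}
The map $\Pi$ is a bounded linear projection onto $\mathcal Z$.

\emph{Step 4: decay in $X^\sigma$.} Let $\zeta(t)$ be smooth, vanish near $t=0$, and equal $1$ for $t\ge T/2$. Then $\zeta w\in E_T^0$ and $\Lambda(\zeta w)=\psi\zeta'w$. Since $|w|\le N\delta^\ell\|w\|_{C^1}$ and $\sigma-\beta<\ell$, the invertibility of $\Lambda_0$ gives
\[
\|\zeta w\|_{E_T}\le N\sup_{t\le T}\|w(t)\|_{C^1}.
\]
The interior Schauder estimate, applied for $t\geq T/2$ as in Lemma \ref{lem:sch}, bounds $\|w(T)\|$ by the same quantity. The embedding $X^\sigma\subset C^1(\overline\Omega)$ is compact, so Ehrling's lemma and \eqref{linb} yield
\[
\|Sv\|\le\tfrac12\|v\|+N\sup_{t\le T}\|w(t)\|_{L_2}.
\]
Apply this to $S^kv-\Pi v$ and use \eqref{L2dec}. We get
\[
\|S^{k+1}v-\Pi v\|\le\tfrac12\|S^kv-\Pi v\|+Ne^{-ckT}\|v\|,
\]
which proves the lemma.
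\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}
The equilibria near $H$ are described by smooth functions that depend smoothly on the parameters. In the chart $\mathcal K$ they form a family $e(z)$, for small $z\in\mathcal Z$, with $e(0)=0$ and $De(0)=\mathrm{Id}$. By uniqueness, $\mathcal F(e(z))=e(z)$.

By Lemma \ref{lem:lin}, we can fix $k$ with $\|S^k-\Pi\|\le1/8$. For sufficiently small $v\in X_0$ and $z\in\mathcal Z$, put $\varrho=v-e(z)$. Continuity of $D\mathcal F^k$ and $De$ gives
\[
\|\mathcal F^k(v)-e(z)-S^k\varrho\|\le\tfrac18\|\varrho\|,\qquad\|e(z+\Pi\varrho)-e(z)-\Pi\varrho\|\le\tfrac18\|\varrho\|.
\]
Consequently,
\begin{equation}\label{contr}
\|\mathcal F^k(v)-e(z+\Pi\varrho)\|\le\tfrac12\|v-e(z)\|.
\end{equation}

Start from $v_0=\mathcal K(w_0)$ and $z_0=0$, and define
\[
v_{j+1}=\mathcal F^k(v_j),\qquad z_{j+1}=z_j+\Pi(v_j-e(z_j)).
\]
If $\eps$ is small, induction with \eqref{contr} shows that all $v_j$ and $z_j$ stay in the required neighborhoods, and that
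\[
\|v_j-e(z_j)\|+\|z_{j+1}-z_j\|\le N2^{-j}\|w_0\|.
\]
Hence $z_j$ converges to some $z_\infty$, and $\|v_j-e(z_\infty)\|\le N2^{-j}\|w_0\|$.

The local solutions join to a global regular solution. Put $w_\infty=\mathcal K^{-1}(e(z_\infty))$. Estimate \eqref{lip} extends the exponential decay of $w(t)-w_\infty$ from the times $jkT$ to all $t\ge0$. In particular, $w(t)$ remains small in $X^\sigma$, and Lemma \ref{lem:uniq} gives uniqueness on every time interval.\qed

\end{document}
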